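# Columnar order for hard squares and hard rectangles of every size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider random packings of aligned $w\times h$ rectangles on $\mathbb Z^2$, with $2\le w\le h$. We prove columnar order at all large fugacities and classify the periodic Gibbs measures. There are exactly $2k$ extremal ones for $k\times k$ squares, and exactly $w$ when $w<h$. This proves the planar case of a conjecture of Hadas and Peled and solves a problem of He. We follow the Jauslin–Lieb strategy of building a Pirogov–Sinai theory around independent one-dimensional systems. The required Peierls estimate is purely entropic. We derive it from an operator-norm bound that replaces reflection positivity.

## 1. Introduction

Fix integers $2\le w\le h$. A *tile* is a translate of $[0,w]\times[0,h]$ by a vector of $\mathbb Z^2$, called its *anchor*. A *packing* is a set of tiles with disjoint interiors. Gibbs measures at fugacity $\lambda$ are defined in the usual way, with weight $\lambda$ per tile. A measure is *periodic* if it is invariant under a full-rank sublattice of $\mathbb Z^2$.

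Whole columns or rows of tiles can slide, so there are uncountably many ground states. The general crystallization theorems for hard-core lattice gases [JLe, MSS] exclude this situation.

**Previous results.** Hadas and Peled [HP] proved that $2\times2$ squares have columnar order at large fugacity, with exactly four extremal periodic Gibbs measures. They conjectured that cubes of side $k$ in $\mathbb Z^d$ have exactly $dk^{d-1}$ such measures [HP, §10.2]. Their proof uses reflection positivity. As they point out, this is unavailable for $k\ge3$, even in the plane.

He [He1, §1.3] recently posed the problem of proving columnar order for aligned rectangles of large aspect ratio, and named $2\times2$ squares as the closest rigorous precedent. The recent results on Heilmann–Lieb models [He2] also rely on reflection positivity. The results on long rods and rectangles [DG, He1] concern nematic order at low packing fraction. To my knowledge, a phase transition in the present model was known only for $w=h=2$.

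**The result.** Let $\mu^{\rm 1D}$ be the law under which all anchors have abscissa in $w\mathbb Z$, and the resulting columns are independent, each with the Gibbs law of hard rods of length $h$ on $\mathbb Z$ at fugacity $\lambda$.

**Theorem 1.** *For all $2\le w\le h$ there are $\lambda_0,C,c>0$ such that, for every $\lambda>\lambda_0$, there is a Gibbs measure $\mu$ with the following properties.*

1. *$\mu$ is extremal and $(w\mathbb Z\times\mathbb Z)$-invariant.*
2. *For each fixed $R$, the total variation distance between $\mu$ and $\mu^{\rm 1D}$ on $[0,R]\times[0,R\lambda^{1/h}]$ tends to $0$ as $\lambda\to\infty$. In particular,*
$$\mu\big((x,y)\text{ is an anchor}\big)\longrightarrow \tfrac1h\mathbf 1_{x\in w\mathbb Z}.$$
3. *If $|f_1|,|f_2|\le1$ and $f_i$ depends on the anchors in a finite set $S_i$, then*
$$|\mathrm{Cov}_\mu(f_1,f_2)|\le C|S_1|e^{-c\,d_\lambda(S_1,S_2)},$$
*where $d_\lambda$ is induced by the norm $|x|+\lambda^{-1/h}|y|$.*
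4. *The extremal periodic Gibbs measures are exactly the $w$ horizontal translates of $\mu$ and, if $w=h$, their $w$ reflections in the diagonal. They are distinct, and every periodic Gibbs measure is a convex combination of them.*

Every case except $w=h=2$ is new. The case $w=h$ is the Hadas–Peled conjecture for $d=2$. The case $w<h$ solves He's problem, without any assumption on the aspect ratio. We do not treat $d\ge3$.

**Method.** The key idea of Jauslin and Lieb [JL] is to expand around solvable columns with a diverging correlation length, instead of around ground states (see also [BKL]). They split the column partition function into its leading term and a decaying correction, absorb the corrections into polymers, and compare the phases inside contours by induction. Sections 2 and 5 carry out this scheme.

In [JL] an interface has a large energy per unit length. Here it has none, and a new estimate is needed. In Section 3 we view a square window as an operator from its left and bottom sides to its right and top sides. Up to a perimeter error, its $\ell^2$ norm is bounded by the free energy of independent columns. This remains true after we reward every kind of non-columnar behaviour. Multiplying these norms gives the Peierls estimate.

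Our "roughness" is a version of the count of sticks in [HP], and we use their observation that perpendicular sticks cannot cross. We also use Doeblin's splitting, grid shifting [HM], Zahradník's truncation and completeness arguments [Z], and disagreement percolation [vdB]. Norm bounds on tensor networks are used for a different purpose in [KR].

## 2. The one-dimensional reference system

### 2.1 Conventions

Put
$$\varepsilon=\lambda^{-1/(wh)},\qquad t=\varepsilon^w=\lambda^{-1/h},\qquad \theta=\frac1{400w},\qquad \eta=\frac1{10wh},\qquad \kappa=\frac\theta{32}.$$
We first choose a large multiple $m$ of $wh$, and then take $t$ small depending on $m$. Let $L$ be a multiple of $m$ with $\sqrt m\le tL\le2\sqrt m$. The constants $C,c$ depend only on $w,h$, while $C_m$ and $O_m$ may also depend on $m$.

A *cell* is a closed unit lattice square. Two unions of cells *meet* if they share a cell, and *touch* if they share a point. Distances are in $\ell^\infty$.

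The *label* of a cell is either "vacant" or its position within its tile. The *state* of a unit edge is the tile crossing it, if there is one. A *configuration* on a finite set $U$ of cells assigns labels so that adjacent cells agree on the state of their common edge. Under a Gibbs measure, given the labels outside $U$, a compatible configuration on $U$ has probability proportional to $\varepsilon^{\#\text{vacancies}}$.

The *input* of a configuration consists of the states of those boundary edges of $U$ that are left or bottom edges of cells of $U$. The states of the other boundary edges form its *output*. An occupied cell belongs to the tile crossing its left or bottom edge. If there is no such tile, it is the lower left cell of its tile. Scanning the cells in order, and using the symmetry under rotation by $\pi$, we obtain:

**(F1)** A configuration is determined by its vacancies and its input. It is also determined by its vacancies and its output.

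The *depth* of a horizontal edge is the number of rows of the crossing tile that lie below it, or $0$ if no tile crosses it. Let $Y\in\mathbb Z/h\mathbb Z$ be the ordinate of the edge minus its depth. Define $X\in\mathbb Z/w\mathbb Z$ on vertical edges in the same way. On the edges of an occupied cell, $X$ and $Y$ are the residues of the anchor, and we assign these values to the cell and its tile as well.

**(F2)** From left to right, $X$ is unchanged across an occupied cell and increases by $1$ across a vacant cell. The same holds for $Y$ from bottom to top. No tile crosses the edge between two occupied cells with different $X$.

### 2.2 Blocks

A *lane* is a vertical strip of width $w$. If a lane contains only tiles that fit it exactly, its depths have the transfer matrix on $\mathbb Z/h\mathbb Z$ with entry $t$ at $(0,0)$, entries $1$ at $(i,i+1)$, and zeros elsewhere.

The characteristic polynomial is $z^h-tz^{h-1}-1$. Its roots are $\omega+t/h+O(t^2)$, where $\omega^h=1$. Let $\xi=1+t/h+O(t^2)$ be the Perron root, and let $M$ be the matrix divided by $\xi$. Choose right and left Perron vectors $\alpha,\beta$ with entries $h^{-1/2}(1+O(t))$ and $\sum_i\alpha(i)\beta(i)=1$. The other eigenvalues of $M$ have modulus at most $1-ct$, and the spectral projections stay bounded as $t\to0$. Hence
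$$M^L(i,i')=\alpha(i)\beta(i')\big(1+O(e^{-c\sqrt m})\big).\tag{1}$$

From now on, the *weight* of a configuration on $U$ is
$$\varepsilon^{\#\text{vacancies}}\Big(\xi^{-1/w}(1-1/m)^{-1/(mL)}\Big)^{\operatorname{area}U}.\tag{2}$$

A *V-block* is a rectangle $[am,(a+1)m]\times[bL,(b+1)L]$ with $a,b\in\mathbb Z$. For $0\le j<w$, its translate by $(j,0)$ is a block of *type* $V_j$. Such a block is *good* if every tile meeting it has $X=j$. If $w=h$, we define H-blocks and the types $H_j$ by reflection in the diagonal. If $w<h$, there are no H-types. We write $B^q$ for the translate of type $q$ of a V- or H-block $B$.

A good block consists of $m/w$ lanes. Let $d,d'$ be the vectors of their depths on its input and output short sides. Write $\alpha(d)=\prod_i\alpha(d_i)$, and similarly for $\beta$. By (1) and (2), the good configurations with these depths have total weight
$$\gamma(d,d')\,\alpha(d)\beta(d'),\qquad 1\le\gamma\le1+3/m.$$
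Given a packing, declare each good block of each type, independently, to be *blank* with probability $1/\gamma$ and *marked* otherwise. A blank block has weight $\alpha(d)\beta(d')$, so it decouples its two ends.

A family $\mathcal B$ of typed blocks is *admissible* if blocks of different types do not touch and the set $\Gamma(\mathcal B)$ of uncovered cells is finite. We define a finite measure $\nu_{\mathcal B}$ on packings, which describes the event that all blocks of $\mathcal B$ are blank.

- A configuration on $\Gamma(\mathcal B)$ must be compatible with the adjacent blocks being good. It receives its weight (2), times $\alpha(d)$ for each input short side and $\beta(d)$ for each output short side of a block of $\mathcal B$ that borders $\Gamma(\mathcal B)$ along that side.
- Each short side shared by two blocks of $\mathcal B$ receives an independent depth vector with law $\alpha(d)\beta(d)$.
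- Each block of $\mathcal B$ is filled independently with a good configuration having the given depths, with probability proportional to its weight.

Blocks inside $\Gamma(\mathcal B)$ receive marks as before. Two properties follow directly from the definition.

**(B1)** If $\mathcal B'=\mathcal B\sqcup\mathcal D\sqcup\mathcal M$ is admissible, then, as measures on packings,
$$\nu_{\mathcal B}(\,\cdot\,;\ \mathcal D\text{ blank},\ \mathcal M\text{ marked})\le(3/m)^{|\mathcal M|}\,\nu_{\mathcal B'},$$
with equality if $\mathcal M=\emptyset$.

**(B2)** The measure on $\Gamma(\mathcal B)$ factorizes over parts that do not touch.

For a finite set $F$ of blocks of one type, let $\nu_F=\nu_{\mathcal B}$, where $\mathcal B$ consists of all other blocks of that type. Let $Z(F)$ be its mass and let $\mu_F=\nu_F/Z(F)$. By symmetry, $Z$ is the same function of the shape of $F$ for all types.

## 3. The entropic estimate

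### 3.1 The cost of a window

A *bar* is a $w\times1$ rectangle of vacant cells or, if $w=h$, a $1\times w$ rectangle of vacant cells. Link two vacant cells if their centres are within distance $2m$, and call the connected classes *groups*. A group is either a bar, or *small* (at most $w$ cells and not a bar), or *large* (more than $w$ cells). The cells of small and large groups are *defects*. Whether a cell is a defect depends only on the labels within distance $3m$ of it.

A *window* is an $m\times m$ lattice square, in any position. Its *rim* consists of its cells that touch its boundary. A window meets at most one group.

The *roughness* $\rho(I)$ of a horizontal lattice segment $I$ of length $m$ is the number of pairs of consecutive edges of $I$ with different $Y$. For vertical segments use $X$ if $w=h$, and put $\rho=0$ if $w<h$. By (F2):

**(F3)** In a window with $n$ vacancies, the roughnesses of parallel cross-sections differ by at most $2n$.

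Call $I$ *rough* if $\rho(I)\ge\theta m$, and put $\hat\rho=\min(\rho,\theta m)$. A window is *smooth* if neither its bottom side nor its left side is rough. The *cost* of a window $Q$ is
$$\varphi(Q)=|\hat\rho(\text{top})-\hat\rho(\text{bottom})|+|\hat\rho(\text{right})-\hat\rho(\text{left})|+tm^2\,\mathbf 1_{Q\text{ smooth}}+m\,\mathbf 1_{Q\text{ has a defect}}.$$

For $z\in\{0,\dots,m-1\}^2$, the *grid* $z$ consists of the windows with corners in $z+m\mathbb Z^2$. Let $\Phi_z(U)$ be the total cost of its windows contained in $U$, and set
$$\Phi(U)=m^{-2}\sum_z\Phi_z(U).$$

### 3.2 One window

Sums over configurations define matrices from inputs to outputs. All norms below are $\ell^2$ operator norms.

**Lemma 2.** *Let $T$ be the matrix obtained by summing over the configurations on a window $Q$ that have at most $w$ vacancies, none in the rim, with the following weights:*

- *$e^{\eta\varphi(Q)}$ if there is no vacancy;*
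- *$te^{\eta\varphi(Q)}$ if the vacancies form a bar, with the defect term of $\varphi$ omitted;*
- *$\varepsilon^{1/3}$ otherwise.*

*Then $\|T\|\le1+t\big(\frac{m^2}{wh}+Cm\big)$.*

**Proof.** *Step 1: tilings.* Call a configuration without vacancies a *tiling*. In a tiling, $X$ is constant along rows and $Y$ is constant along columns. If two adjacent rows have different $X$, no tile crosses the line between them, so $Y$ is constant on $Q$. Thus $X$ or $Y$ is constant on $Q$. If $X$ is constant, then $Q$ splits into lanes, each with an arbitrary value of $Y$. The two outer lanes may be partial.

Let $T_0$ be the matrix that counts tilings. By (F1) it is a partial permutation matrix. The projections $\Pi=T_0^*T_0$ and $\Pi'=T_0T_0^*$ are onto the inputs and outputs of tilings.

*Step 2: orthogonality.* Let $T'$ be the part of $T$ coming from the third class of configurations. We claim that $T'\Pi=0$ and $\Pi'T'=0$.

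Consider a configuration with at least one vacancy, none in the rim, whose input is that of a tiling with constant $X$. Let $x$ be the least abscissa of the left edge of a vacant cell. By (F2), all vertical edges of $Q$ at abscissa $x$ have the same $X$. One of them is uncrossed, so all are.

Take a maximal vertical run of vacant cells just to the right of this line. The tiles directly above and below the run both span $[x,x+w]$. If the run has fewer than $h$ cells, no tile fits between these two tiles, so the whole gap between them is vacant. The gap does not reach the rim.

The vacancies therefore contain $h$ consecutive cells of a column or $w$ consecutive cells of a row. Exchanging the axes gives the same conclusion when $Y$ is constant. If there are at most $w$ vacancies, they must form a bar. Hence $T'\Pi=0$, and rotation by $\pi$ gives $\Pi'T'=0$.

*Step 3: first-order perturbation.* We have $T=T_0+T'+tE+O_m(t^2)$, where $E\ge0$ does not depend on $t$. Also $\|T'\|\le\frac12$ for small $t$. By Step 2,
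$$(T_0+T')^*(T_0+T')=\Pi+T'^*T'.$$
This operator equals $1$ on the range of $\Pi$ and has norm at most $\frac14$ on its orthogonal complement. Consequently
$$\|T\|^2\le1+2t\,\lambda_{\max}(G)+O_m(t^2),\qquad G=\tfrac12\Pi(T_0^*E+E^*T_0)\Pi.$$
Here $G$ is a symmetric nonnegative matrix indexed by tilings. It remains to show that $\lambda_{\max}(G)\le m^2/(wh)+Cm$.

*Step 4: the entries of $G$.* For a tiling $\sigma$, put $\rho(\sigma)=\rho(\text{bottom})+\rho(\text{left})$. At least one of the two summands vanishes. The smoothness term contributes $\eta m^2\mathbf 1_{\rho(\sigma)<\theta m}$ to the diagonal of $G$.

Suppose a configuration with one horizontal bar has the input of $\sigma$ and the output of $\sigma'$. By (F2), these two tilings have the same $X$. Their values of $Y$ differ by $1$ on the $w$ columns of the bar and agree elsewhere. So $Y$ is not constant in both, and hence $X$ is constant.

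The bar then lies across an inner lane, and $\sigma'$ is obtained from $\sigma$ by adding $1$ to $Y$ in that lane. The ordinate of the bar is determined modulo $h$, which leaves at most $m/h$ positions.

Thus, if $X$ is constant, the off-diagonal entries in the row of $\sigma$ are bounded by a family of *moves*. A move chooses one of at most $m/w$ inner lanes and changes its $Y$ by $\pm1$. Its coefficient is
$$\frac m{2h}\,e^{\eta|\hat\rho(\sigma')-\hat\rho(\sigma)|}.$$
If $w=h$ and $Y$ is constant, vertical bars give the reflected family of moves. Both families occur only when $\rho(\sigma)=0$.

*Step 5: a Schur test.* Put
$$a(\sigma)=\Big(1-\frac{\rho(\sigma)}{2\theta m}\Big)_+,\qquad \psi(\sigma)=e^{\theta m\,a(\sigma)^2}.$$
A move changes $\rho$ by some $\Delta\in[-2,2]$. By Taylor's formula,
$$\psi(\sigma')/\psi(\sigma)\le e^{-a\Delta}(1+C/m),\qquad a=a(\sigma).$$
We have $\Delta=2$ unless the lane already differs from a neighbour. If $a>0$, there are at most $2\rho(\sigma)\le m/(100w)$ such lanes. For all $a\in[0,1]$, one family of moves therefore satisfies
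$$\frac m{2h}\sum_{\text{moves}}\frac{\psi(\sigma')}{\psi(\sigma)}\le\frac{m^2}{wh}\big(0.99e^{-2a}+0.01e^{2a}\big)+Cm\le\frac{m^2}{wh}\Big(1-\frac{3a}4\Big)+Cm.$$
The last inequality follows by convexity from the cases $a=0$ and $a=1$.

If $\rho(\sigma)\ge\theta m+2$, there is one family, there is no diagonal term, and $\hat\rho$ does not change. So $G\psi(\sigma)/\psi(\sigma)\le m^2/(wh)+Cm$.

Otherwise there is one family and $a\ge\frac13$, or there are at most two families and $a=1$. In both cases
$$\frac{G\psi(\sigma)}{\psi(\sigma)}\le\frac{m^2}{wh}\Big(\frac34e^{2\eta}+\frac1{10}\Big)+Cm\le\frac{m^2}{wh}+Cm.$$
Since $\lambda_{\max}(G)\le\max(G\psi/\psi)$, the lemma follows. ∎

### 3.3 Arbitrary regions

**Proposition 3.** *Let $\mathcal B$ be admissible, let $\Gamma=\Gamma(\mathcal B)$, and let $U$ be a finite set of cells. Suppose that $\operatorname{area}\Gamma\le nmL$ and that at most $n$ blocks of $\mathcal B$ come within distance $5m$ of $\Gamma\cup U$. Then*
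$$\int e^{\eta\Phi(U)}\,d\nu_{\mathcal B}\le e^{C\sqrt m\,n}.$$

**Proof.** Let $\Lambda$ be the union of $\Gamma$ and those blocks. By (B1), the integral is at most a sum over the configurations on $\Lambda$ in which those blocks are good. Each term is the weight (2), times $e^{\eta\Phi(U)}$, times the boundary factors.

The boundary factors form one vector on inputs and one on outputs. These are tensor products of basis vectors and of at most $Cnm$ copies of $\alpha$ and $\beta$. The product of their norms is therefore at most $e^{Cnmt}\le e^n$. The area factor in (2) is at most
$$\exp\big(-t\operatorname{area}(\Lambda)/(wh)+Cn\big).\tag{3}$$
We form groups using only the vacancies in $\Lambda$, which does not change $\Phi(U)$. In any grid, at most $N=5nL/m$ windows meet $\Lambda$.

*Step 1: shifting the grid.* The *frame* of a grid is the union of the rims of its windows. Let $k$ be the number of small groups, and let $k_z$ be the number of those that meet the frame of grid $z$. The average of $k_z$ over $z$ is at most $4wk/m$. For $m\ge8w^2$, Jensen's inequality gives
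$$e^{\eta\Phi(U)}\le m^{-2}\sum_ze^{\eta\Phi_z(U)}\,t^{\,k_z-4wk/m}\le m^{-2}\sum_ze^{\eta\Phi_z(U)}\,t^{\,k_z}\varepsilon^{-k/2}.$$
It suffices to bound the sum for each fixed $z$. From now on, all windows belong to this grid.

*Step 2: pinned groups.* Call a group *pinned* if it is large or meets the frame. Assign to a pinned group $g$ the factor $\varepsilon^{|g|}$, its share of $t^{k_z}\varepsilon^{-k/2}$, and the factors $e^{\eta\varphi(Q)}$ of the windows $Q\subset U$ that meet it. By (F3), the product is at most

- $Ct$ if $g$ is a bar;
- $C_mt\varepsilon^{1/2}$ if $g$ is small;
- $(C_m\varepsilon)^{|g|}$ if $g$ is large.

At most $CmN$ possible bars meet the frame. At most $C_m^{\,i}$ possible groups of $i$ cells contain a given cell. Recall that $\varepsilon^{w+1}=t\varepsilon$. The sum over all families of pinned groups of the product of their factors is therefore at most
$$\exp\big(N(Ctm+C_mt\varepsilon^{1/2})\big)\le e^{CtmN}.\tag{4}$$

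*Step 3: the remaining sum.* Fix the pinned groups. Drop all constraints between windows except the agreement of edge states. The remaining sum is then at most the contraction of nonnegative matrices $T_Q$, one on each set $Q\cap\Lambda$. There are three cases.

(a) *$Q$ meets a pinned group.* Its vacancies are prescribed, so $\|T_Q\|\le1$ by (F1).

(b) *$Q\subset\Lambda$ meets no pinned group.* An unpinned bar lies in a single window. An unpinned small group has a factor $\varepsilon^{|g|-1/2}\le\varepsilon^{|g|/2}$. It thus gives each window that it meets a factor at most $\varepsilon^{1/2}e^{\eta\varphi}\le\varepsilon^{1/3}$. So we may take for $T_Q$ the matrix of Lemma 2.

(c) *$Q\not\subset\Lambda$ meets no pinned group.* Then $Q$ avoids $\Gamma\cup U$, so it is covered by blocks of a single type, say $V_j$. The set $Q\cap\Lambda$ lies in good blocks. It therefore has either no vacancy or exactly one bar, lying across a lane.

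Each lane meets $Q\cap\Lambda$ in a rectangle. The input determines the ordinate of a bar in that lane modulo $h$, and so does the output. By (F1), the one-bar matrix has row and column sums at most $t(\operatorname{area}(Q\cap\Lambda)/(wh)+m)$. This also bounds its norm. The vacancy-free matrix has norm at most $1$.

In every case
$$\|T_Q\|\le\exp\big(t\operatorname{area}(Q\cap\Lambda)/(wh)+Ctm\big).$$
Order the windows row by row from the bottom, and from left to right in each row. Every edge between two windows is an output of the earlier one and an input of the later one. The contraction is thus a composition of operators $T_Q\otimes\mathrm{Id}$, and its norm is at most $\prod_Q\|T_Q\|$.

The area terms cancel against (3). Together with (4), this leaves $e^{CtmN+Cn}$. Finally, $tmN=5ntL\le10\sqrt m\,n$. ∎

## 4. Regions of small cost are ordered

A *superblock* is an $L\times L$ square with corners in $L\mathbb Z^2$. Let $P$ be a superblock, a V-block or an H-block. Write $P^{(i)}$ for its concentric dilate by the factor $2i+1$, and put $\operatorname{size}P=\operatorname{area}P/(mL)$. Call $P$ *hot* if
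$$\Phi(P^{(5)})\ge\kappa m\operatorname{size}P,$$
and *cold* otherwise.

A *V-strip* is a rectangle of width $m$ that has no defects and whose horizontal cross-sections all have roughness greater than $2w$. A superblock $S$ is *vertical* if some V-strip has its horizontal range inside that of $S$ and spans the height of $S^{(1)}$. H-strips and *horizontal* superblocks are defined by exchanging the axes. They exist only if $w=h$.

**Lemma 4.**

1. *A vertical and a horizontal superblock cannot coincide or touch. A horizontal superblock contains no good $V_0$-block.*
2. *Every cold superblock is vertical or horizontal.*
3. *Let $B$ be a cold V-block in a cold vertical superblock. Then $B^{(2)}$ has no defects, and $X$ is constant on its occupied cells. The reflected statement holds for H-blocks.*

**Proof.** (1) If the first assertion failed, a V-strip and an H-strip would cross in a window. This window has no defects, so it has at most $w$ vacancies. Its left side has roughness greater than $2w$, so two adjacent vacancy-free rows have different $X$. The line between them is uncrossed and has roughness $0$, a contradiction.

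For the second assertion, note that the long sides of a good block are uncrossed.

(2) Let $S$ be cold. By Markov's inequality, $\Phi_z(S^{(5)})<2\kappa L$ for more than half of the grids $z$. Fix such a grid, and consider the array of its windows inside $S^{(5)}$.

Call a row or column of windows *cheap* if its total cost is less than $\theta m/4$. Fewer than $L/(4m)$ rows fail to be cheap, and the same holds for columns. A cheap row or column has no defects. It has fewer than $\theta/(4tm)\le L/(4m)$ smooth windows.

Suppose a cheap column contains a window with a rough bottom side. Then all horizontal sides of its windows have roughness greater than $3\theta m/4$. By (F3), the column is a V-strip. Likewise, a cheap row containing a window with a rough left side is an H-strip.

At least $L/m-1$ rows lie within the vertical range of $S$. So every cheap column crosses a cheap one of these rows in a window that is not smooth. We conclude:

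> Either $S$ is horizontal, or every cheap column is a V-strip.

Some cheap column lies within the horizontal range of $S$. This proves (2).

(3) By Markov's inequality, we can choose the grid so that also $\Phi_z(B^{(5)})<2\kappa m$. Then all columns in $B^{(5)}$ are cheap. By (1), $S$ is not horizontal, so all these columns are V-strips. They cover $B^{(4)}$. Hence $B^{(4)}$ has no defects and contains no uncrossed horizontal lattice segment of length $2m$.

Suppose a vertical bar meets $B^{(2)}$. Compare the row of its top cell with the row above. Within distance $2m$, that cell is the only vacancy in these two rows. By (F2), the rows have different $X$ on at least one side of it. This gives an uncrossed segment of length $2m$, which is impossible.

So only horizontal bars meet $B^{(2)}$, and $X$ is constant on the occupied cells of each of its rows. Different values in adjacent rows would again give a long uncrossed segment. ∎

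## 5. Contours

### 5.1 The polymer representation

We use the following standard fact of plane topology.

**(T)** Each component of the complement of a closed connected subset of the sphere has connected frontier (topological boundary).

Consider blocks of one type. A finite set $F$ of blocks is *full* if its complement is connected through shared sides. Let $\partial F$ be the set of blocks of $F$ that share a side with the complement.

A *droplet* is a nonempty full set $A$ whose union is connected. By (T), $\partial A$ is connected. Let $\operatorname{Int}A$ be the set of blocks of $A$ that do not touch $\partial A$. This set is full. If two droplets have boundaries that do not touch, then either the droplets do not touch or one lies in the interior of the other. Define
$$\zeta(A)=\frac{\nu_A(\mathcal N_A)}{Z(\operatorname{Int}A)},\qquad \mathcal N_A=\{\text{no block of }\partial A\text{ is blank}\}.$$

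In a full set $F$, take the connected components of the non-blank blocks, fill their holes, and keep the maximal sets. We call these the *outer droplets*. By (B1) and (B2), the event that they are $A_1,\dots,A_k$ has $\nu_F$-mass $\prod_i\zeta(A_i)Z(\operatorname{Int}A_i)$. Iterating gives
$$Z(F)=\sum_{\mathcal A}\prod_{A\in\mathcal A}\zeta(A),\tag{5}$$
where $\mathcal A$ runs over the families of droplets in $F$ whose boundaries pairwise do not touch.

We use the standard consequence of the cluster expansion ([KP]; [FV, Chapter 7]). There is an absolute constant $\tau$ with the following property. Replace $\zeta$ in (5) by any translation-invariant weights with $0\le\hat\zeta(A)\le e^{-\tau|\partial A|}$, and call the result $\hat Z(F)$. Then there is $p\in[0,1]$ such that
$$\big|\log\hat Z(F)-p|F|\big|\le|\partial F|\qquad\text{for every full }F.\tag{6}$$
We apply this with $\hat\zeta(A)=\min(\zeta(A),e^{-\tau|\partial A|})$. By symmetry, $p$ is the same for all types.

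### 5.2 The Peierls bound

**Proposition 5.** *Every droplet satisfies $\zeta(A)\le(C/m)^{|\partial A|}$. In particular, for large $m$ we have $\zeta=\hat\zeta$, and (6) holds for $Z$.*

**Proof.** We induct on $|A|$. We may therefore use (6) for $Z(F)$ whenever $F$ is full, of any type, and $|F|<|A|$.

Take $A$ of type $V_0$, and work under $\nu_A$ on the event $\mathcal N_A$. The *exterior* is the union of the $V_0$-blocks outside $A$. All these blocks are good.

*Step 1: pieces.* We partition the plane into *pieces*.

A superblock is *bad* if it lies in $W^{(20)}$ for some hot superblock $W$. Each bad superblock is a piece.

If a superblock $S$ is not bad, all superblocks in $S^{(20)}$ are cold. By Lemma 4 they all have the same orientation. Cut $S$ into V-blocks or H-blocks according to this orientation. These blocks are the remaining pieces. Such a block is *bad* if it lies in $W^{(9)}$ for some hot block $W$ of the same orientation.

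In both cases we call $W$ a *witness* of the bad piece, and we call $W^{(20)}$ or $W^{(9)}$ its *zone*. Every zone is covered by bad pieces. For a bad block in $S$, this holds because its zone lies in $S^{(18)}$.

By Lemma 4(3), a piece $P$ that is not bad has a well-defined *type* $q$, given by the constant residue on $P^{(2)}$. The block $P^q$ is good. Lemma 4 also gives the following.

- Non-bad pieces that touch have the same type.
- A non-bad superblock that touches the exterior is vertical.
- A non-bad piece that touches the exterior has type $V_0$.

In particular, if a non-bad piece $P$ meets $A$, then $P$ and $P^q$ lie in $A$.

Call a piece meeting $A$ *special* if it is bad or if $P^q$ is marked. Every block of $\partial A$ lies in a special piece. Let $K$ be the connected component of special pieces that contains $\partial A$. Let $s_1$ be the number of its non-bad pieces and $s_2$ the total size of its bad pieces. Then
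$$s:=\operatorname{size}K=s_1+s_2\ge|\partial A|.$$

*Step 2: the holes of $K$.* Let $D$ be a component of the complement of the union of $K$ and the exterior. Up to its frontier, $D$ is a union of pieces. We call those that touch the frontier its *layer*.

Layer pieces touch $K$, so they are not special. By (T), they all have the same type $q$, and their translates of type $q$ are blank. If $D$ contains a block piece of the other orientation, it contains the whole superblock of that piece. Hence $D$ is a union of blocks with the orientation of $q$.

Let $D^\circ$ be the set of these blocks outside the layer. Its complement consists of all blocks touching the connected set $\mathbb R^2\setminus D$, so $D^\circ$ is full. The layers contain at most $Cs$ blocks in total, and $\sum_D|D^\circ|<|A|$. The induction hypothesis gives
$$\prod_DZ(D^\circ)\le e^{p|A|+Cs}.\tag{7}$$

*Step 3: counting.* Record $K$, which of its pieces are bad, one witness for each bad piece, and the types of the other pieces of $K$ and of the holes. For given $s$, there are at most $C^s$ possible records.

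To see this, explore $K$ from a fixed block of $\partial A$. At each piece $P$, list the pieces of $K$ that touch it. Block pieces of different orientations never touch, so there are at most $C\operatorname{size}P$ candidates. Each piece has at most $C$ possible witnesses or types, and there are at most $Cs$ holes.

*Step 4: the mass of a record.* Fix a record, and let $U$ be the union of the sets $W^{(5)}$ over its witnesses. A witness $W$ of $P$ satisfies $W^{(5)}\subset P^{(25)}$. So any given window lies in $W^{(5)}$ for at most $C$ pieces $P$. It follows that
$$\Phi(U)\ge cms_2.\tag{8}$$

Let $\mathcal B$ consist of the exterior blocks, the non-bad pieces of $K$, and the blocks of all the holes, each translated according to its type. Before translation, any two of these blocks that touch have the same type, and any two that do not touch are at distance at least $m$. The translations are shorter than $w$. Hence $\mathcal B$ is admissible, and $\Gamma=\Gamma(\mathcal B)$ lies within distance $w$ of the bad pieces of $K$.

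Each recorded zone is connected and covered by bad pieces. It therefore lies in the union of the exterior and the bad pieces of $K$. The cost $\Phi(U)$ depends only on labels within distance $3m$ of $U$. These lie at least $m$ inside the zones, and hence in $\Gamma$ or in the exterior.

Apply (B1) to the blank layers and the $s_1$ marked blocks, and then apply (B2). The record has mass at most
$$(3/m)^{s_1}\,\prod_DZ(D^\circ)\ \nu_{\mathcal B}\big(\Phi(U)\ge cms_2\big).\tag{9}$$

We check that Proposition 3 applies with $n\le Cs_2$. The bound on the area of $\Gamma$ is clear. Every block of $\mathcal B$ within distance $5m$ of $\Gamma\cup U$ comes, before translation, within distance $6m$ of a zone. For a superblock zone there are at most $CL/m$ such blocks.

For a block zone, all nearby superblocks are cold and have the orientation of the zone. Nearby exterior blocks and non-bad pieces thus have that orientation. So does any nearby hole, because the zone is outside the hole and the layer must then also come near. Hence there are at most $C$ such blocks.

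Proposition 3 and Markov's inequality now give, for large $m$,
$$\nu_{\mathcal B}\big(\Phi(U)\ge cms_2\big)\le e^{(C\sqrt m-c\eta m)s_2}\le m^{-s_2}.$$

*Step 5: conclusion.* Combining this with (7), (9) and Step 3, we obtain
$$\nu_A\big(\mathcal N_A,\ \operatorname{size}K=s\big)\le e^{p|A|}(C/m)^s.\tag{10}$$
The induction hypothesis also gives $Z(\operatorname{Int}A)\ge e^{p|A|-C|\partial A|}$. Summing (10) over $s\ge|\partial A|$ yields $\zeta(A)\le(C/m)^{|\partial A|}$. The constant depends neither on $m$ nor on $A$. So the bound is at most $e^{-\tau|\partial A|}$ for large $m$, and the induction closes. ∎

In particular, (10) holds for every droplet.

## 6. Proof of Theorem 1

### 6.1 Construction and decay of correlations

In this subsection all blocks have type $V_0$, and distances between blocks are measured in their index lattice $\mathbb Z^2$.

Take independent samples from $\mu_F$ and $\mu_{F'}$, where $F,F'$ are full. Call a block *open* if it is non-blank in at least one sample. Every open block lies in an outer droplet of one of the samples. By (5), given distinct droplets are all outer droplets of a sample with probability at most the product of their weights $\zeta$.

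Suppose that a path of touching open blocks starts at or next to a block $B$ and reaches distance $R\ge0$ from it. Then there is a chain of distinct droplets, each labelled by its sample, which starts at a droplet touching $B$ and in which consecutive droplets touch. A droplet spans at most $|\partial A|$ blocks in each direction, so the chain has $\sum_i|\partial A_i|\ge R$. By Proposition 5, the probability of such a path is at most
$$e^{-R}\sum_{k\ge1}\Big(2\sum_{A\text{ touching }B}|A|\,e^{|\partial A|}\zeta(A)\Big)^k\le\frac Cm\,e^{-R}.\tag{11}$$

Let $|f_1|\le1$ depend on a finite set $S$ of blocks. Let $\mathcal C$ consist of $S$ and all open blocks joined to it by open paths. The blocks outside $\mathcal C$ that touch it are blank in both samples.

Condition on $\mathcal C$, and suppose that $\mathcal C\subset F\cap F'$. By (B1) and (B2), the two configurations on $\mathcal C$ are exchangeable. They are also independent of the configurations on the blocks that do not touch $\mathcal C$. Exchanging them and using (11), we find
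$$|\mu_F(f_1)-\mu_{F'}(f_1)|\le C|S|e^{-R}\tag{12}$$
whenever $F\cap F'$ contains the $R$-neighbourhood of $S$.

Now take $F=F'$, and write the covariance as $\frac12\mathbb E[(f_1-f_1')(f_2-f_2')]$, where primes refer to the second sample. For $F$ as in (12), the same exchange gives
$$|\mathrm{Cov}_{\mu_F}(f_1,f_2)|\le C|S|e^{-R}\tag{13}$$
if $|f_2|\le1$ depends on blocks at distance at least $R$ from $S$.

By (12), $\mu_F$ converges as $F$ exhausts the plane through full sets. The limit $\mu=\mu_{V_0}$ is a Gibbs measure invariant under $m\mathbb Z\times L\mathbb Z$. Define $\mu_q$ for the other types by symmetry. For fixed $m$ we have $L\le2\sqrt m\,\lambda^{1/h}$, so (13) proves part 3.

### 6.2 The local law

By (11), a given block $B$ and its two vertical neighbours are all blank with $\mu$-probability at least $1-C/m$. Conditionally on this event, the end depths $d,d'$ of $B$ are independent, each with law $\alpha\beta$.

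Under $\mu^{\rm 1D}$ their joint law is $\beta(d)\alpha(d')\prod_iM^L(d_i,d_i')$. Given the end depths, the two measures fill $B$ in the same way. By (1),
$$\|\mu-\mu^{\rm 1D}\|_{\mathrm{TV}\text{ on }B}\le C/m.\tag{14}$$
In particular, for all $(x,y)$,
$$\Big|\mu\big((x,y)\text{ is an anchor}\big)-\tfrac1h\mathbf 1_{x\in w\mathbb Z}\Big|\le C/m.\tag{15}$$
For large $m$, no other $\mu_q$ satisfies (15). So the measures $\mu_q$ are distinct.

### 6.3 Extremality

For a box $\Lambda$, let $\mathcal E_q(R,\Lambda)$ be the event that some full set $F$ of $q$-blocks contains $[-R,R]^2$, and all $q$-blocks outside $F$ that touch it are blank and lie in $\Lambda$.

The union of two such sets, with its holes filled, is another such set. So on this event there is a largest one. The event that the largest one equals a given $F$ depends only on which $q$-blocks outside $F$ are blank. Under any Gibbs measure $\mu'$, the conditional law in $F$ given this event is $\mu_F$. By (12), applied to nonnegative local functions,
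$$\mu'\ge a_q(\mu')\,\mu_q,\qquad a_q(\mu'):=\lim_{R\to\infty}\sup_\Lambda\mu'\big(\mathcal E_q(R,\Lambda)\big).\tag{16}$$

By (11), all clusters of non-blank $q$-blocks are $\mu_q$-almost surely finite. Let $\mu'$ be $\mu_q$ conditioned on a tail event of positive probability. Then $\mu'$ is a Gibbs measure with $a_q(\mu')=1$, so $\mu'=\mu_q$ by (16). Hence $\mu_q$ is tail trivial, and therefore extremal.

### 6.4 There are no other periodic phases

Let $\mu'$ be a periodic Gibbs measure. It is invariant under $\ell\mathbb Z^2$ for some multiple $\ell$ of $L$. Its ergodic components are Gibbs measures [G, Chapter 14], so we may assume that it is ergodic.

It suffices to show that $a_q(\mu')>0$ for some $q$. Indeed, (16) then makes the invariant measure $\mu_q$ absolutely continuous with respect to the ergodic measure $\mu'$, which forces $\mu'=\mu_q$.

Let $A=[-n\ell,n\ell]^2$, viewed as a droplet of type $V_0$. Let $\Lambda$ be $A$ with a boundary band of width $4h$ removed. Below, $C'$ and $c'$ may depend on everything except $n$. We claim that every event $\mathcal F$ determined by the labels and marks in $\Lambda$ satisfies
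$$\mu'(\mathcal F)\le e^{C'n}\,\nu_A(\mathcal F\cap\mathcal N_A)/Z(A).\tag{17}$$

Changing a configuration within bounded distance of the frontier of $A$ changes its weight by a factor at most $e^{C'n}$, and any such map is at most $e^{C'n}$-to-one. Any feasible boundary states on $\Lambda$ can be produced by such a change: delete the nearby tiles and insert the prescribed crossing tiles. Hence the partition function on $\Lambda$, with any feasible boundary states, is at least $e^{-C'n}Z(A)$. By the Gibbs property, a configuration on $\Lambda$ has $\mu'$-probability at most $e^{C'n}/Z(A)$ times its weight.

Extend such a configuration to $A$ by completing its crossing tiles and placing, inside the band, one tile with $X\ne0$ in each block of $\partial A$. The extension lies in $\mathcal N_A$, and its weight is smaller by a factor at most $e^{C'n}$. This proves (17).

Fix $R$. Call $v\in\ell\mathbb Z^2\cap A$ *surrounded* if, for some $q$, the event $\mathcal E_q(R,\Lambda)$ holds with $v+[-R,R]^2$ in place of $[-R,R]^2$. Let $\mathcal F$ be the event that fewer than half of these points are surrounded.

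On $\mathcal N_A$, every such $v$ at distance more than $R+2L$ from $K$ is surrounded. Indeed, it lies in a hole $D$, and we may take for $F$ the translate of $D^\circ$ of the type of $D$. So $\mathcal F\cap\mathcal N_A$ forces $\operatorname{size}K\ge c'n^2$. By (17), (10) and (6),
$$\mu'(\mathcal F)\le e^{C'n}\sum_{s\ge c'n^2}(C/m)^s\longrightarrow0\qquad(n\to\infty).$$

Thus, for large $n$, some $v$ is surrounded with probability at least $\frac13$. By invariance,
$$\sum_q\sup_\Lambda\mu'\big(\mathcal E_q(R,\Lambda)\big)\ge\tfrac13.$$
This holds for every $R$, so $a_q(\mu')>0$ for some $q$. This proves part 4.

### 6.5 Conclusion

A translate of $\mu$ by a vector of $w\mathbb Z\times\mathbb Z$ is extremal and periodic, and it satisfies (15). By part 4 it equals $\mu$. This proves part 1.

The same argument shows that the construction with any larger $m$ gives the same measure $\mu$, once $\lambda$ is large enough for that $m$. If $m\ge R^2$, the rectangle $[0,R]\times[0,R/t]$ lies in one block. So (14) bounds the limit superior of the distance in part 2 by $C/m$. Since $m$ is arbitrary, part 2 follows. ∎
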